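\documentclass[oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Int}{int}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{A waist theorem for mean convex regions in Euclidean and hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a region in $\R^{n+1}$, $n\ge3$, whose boundary has mean curvature at least one maps continuously to an $(n-1)$-dimensional complex with fibers of bounded diameter and bounded area. This is the mean convex version of Gromov's width/waist conjecture. The main step is a quantitative Frankel theorem: every chord of the region can be pushed into the complement across a disk of controlled area. Both results extend to hyperbolic space.
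\end{abstract}

\maketitle

\section{Introduction}

A positive lower bound on mean curvature, like one on scalar curvature, is expected to make a space small in two directions. Gromov~\cite{Gro19} formulated several conjectures along these lines. The first says that if a connected mean convex region in $\R^{n+1}$ has disconnected boundary, then $\inf H=0$ on each boundary component. This analog of Frankel's theorem~\cite{Fra61} was proved by Xue~\cite{Xue26} and by Ge~\cite{Ge26}. The second says that a region with $H\ge n$ can be moved, within itself and by a bounded distance, onto a set of codimension two.

Gromov presents the second conjecture as a model for the statement that a manifold with scalar curvature at least one maps to a polyhedron of codimension two with fibers of bounded diameter. There he asks whether the \emph{areas} of the fibers can be bounded as well. The statement with both bounds is his width/waist conjecture (\cite{Gro23}, section 3.10; see also~\cite{Gro17}, section 3). We prove its mean convex version.

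\begin{theorem}\label{waist-Rn}
Let $n\ge3$ and let $\Omega\subset\R^{n+1}$ be a region, bounded or not, whose boundary has mean curvature $H\ge1$. Then there is a continuous map $F$ from $\ov\Omega$ to a simplicial complex $P$ of dimension $n-1$ such that
\[
\diam F^{-1}(\xi)\le C(n),\qquad \mathcal H^2\big(F^{-1}(\xi)\big)\le C(n)\qquad\text{for every }\xi\in P .
\]
\end{theorem}

\begin{remark}
For three-manifolds of positive scalar curvature, slicings with both bounds were constructed by Liokumovich--Maximo~\cite{LM23} and Liokumovich--Wang~\cite{LW23}. Wang--Zhu~\cite{WZ21} proved the diameter bound for mean convex three-manifolds with non-negative Ricci curvature. In higher dimensions, the diameter bound for positive scalar curvature was recently obtained in~\cite{OAI26}, also under a spectral hypothesis. Since doubling turns mean curvature into scalar curvature, the diameter bound in theorem~\ref{waist-Rn} should be seen as a companion of that work, which we do not use. The new point is the area bound. To our knowledge it was not known in any ambient dimension above three. We do not prove the area bound for general manifolds of positive scalar curvature, and our constants are not sharp.
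\end{remark}

The following conventions are used throughout.

\begin{definition}
$M^{n+1}$ is the simply connected space form of curvature $-\kappa^2$, where $\kappa\ge0$ and $n\ge2$. A \textbf{region} $\Omega\subset M$ is the interior of a closed smooth domain with non-empty boundary. We write $A=M\setminus\Omega$, and $H$ for the sum of the principal curvatures of $\partial\Omega$ with respect to the inward normal. Diameters are measured in $M$.

A \textbf{chord} is a geodesic segment $[x,y]$ with $x,y\in A$. Paths and homotopies are Lipschitz, and homotopies fix the endpoints. The area of a homotopy is counted with multiplicity.
\end{definition}

Gromov also suggests studying regions in hyperbolic space that are more curved than horoballs~\cite{Gro19}. Theorem~\ref{waist-Rn} is the case $\kappa=0$ of the next statement.

\begin{theorem}\label{waist}
Let $n\ge 3$ and let $\Omega\subset M$ be a region with $H\ge n\kappa+1$. Then there is a continuous map from $\ov\Omega$ to a simplicial complex of dimension $n-1$ all of whose fibers have diameter and $\mathcal H^2$-measure at most $C(n,\kappa)$.
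\end{theorem}

Under this curvature condition, the theorem of~\cite{Xue26} says that $A$ is connected. The main step of our proof makes this quantitative.

\begin{theorem}[Quantitative Frankel theorem]\label{filling}
For each $n\ge2$ there is $\beta=\beta(n)>0$ with the following property. Let $\Omega\subset M$ be a region with $H\ge n\kappa+1$. Then every chord $[x,y]$ of length $\ell\le D$ is homotopic to a path in $A$ by a homotopy that has area at most $C\ell^{1+\beta}$ and stays in $B(x,C\ell^\beta)$. Here $C=C(n,\kappa,D)$.
\end{theorem}

No bound on the second fundamental form or on the topology of $\partial\Omega$ is assumed. A consequence is a linear isoperimetric inequality for the pair $(M,A)$.

\begin{corollary}\label{linear}
Under the same assumptions, every path of length $\ell$ with endpoints in $A$ is homotopic to a path in $A$ with area at most $C(n,\kappa)\ell$.
\end{corollary}

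Three examples show the limits of these statements.

\begin{example}
The cylinder $\{x_1^2+x_2^2<1\}\subset\R^{n+1}$ has $H=1$ and contains a copy of $\R^{n-1}$. By Lebesgue's covering theorem, the dimension of $P$ in theorem~\ref{waist-Rn} cannot be lowered.
\end{example}

\begin{example}
For $\kappa>0$, a horoball has $H=n\kappa$ and contains arbitrarily large balls. So theorem~\ref{waist} fails at the threshold $n\kappa$.
\end{example}

\begin{example}
For $\ell<1$, the ellipsoid $\{(v,z)\in\R^n\times\R:|v|^2/\ell+z^2/\ell^2<1\}$ has $H\ge1$. Push its short axis into $A$ by any homotopy. By a degree argument, the image of the homotopy under $(v,z)\mapsto(|v|,z)$ covers $(0,\sqrt\ell/2)\times(-\ell/2,\ell/2)$. Hence theorem~\ref{filling} cannot hold with $\beta>1/2$. We do not know whether it holds with $\beta=1/2$.
\end{example}

\subsection*{Ideas of the proof}
The complement of the $1$-skeleton of a triangulation of $M$ is sliced by surfaces of bounded size. So we try to move the $1$-skeleton into $A$. This costs each slice roughly the area swept out by the nearby edges, and theorem~\ref{filling} bounds that area.

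The second variation argument of Frankel and Xue shows that a chord can always be shortened. It does not bound the area swept out, because the shortening may consist of arbitrarily many tiny steps in changing directions. We therefore allow the endpoints to jump across $\Omega$, and charge $\ell^{1+\beta}$ for a jump of length $\ell$. We then pick a chord that is hardest to improve, using a penalized maximum in the spirit of~\cite{Ilm96,Xue26}.

Since the charge is superadditive, $\Omega$ contains a small slab around this chord. The two sides of the slab can be replaced by Lipschitz envelopes, which are a supersolution and a subsolution of the minimal surface equation. Along a typical straight line, the chord can be slid between the envelopes with very few jumps. A De Giorgi iteration and an induction on scales then show that the slab extends to a radius much larger than its thickness. At that radius, the shortening caused by $H\ge1$ exceeds the cost of the swept area, which is a contradiction.

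\section{Properties of Lipschitz envelopes}

We write points of $\R^{n+1}$ as $(v,z)\in\R^n\times\R$, and $B_r$ for the ball of radius $r$ about $0$ in $\R^n$. Put $\omega=1+1/n$. \emph{Supersolution} and \emph{subsolution} refer to a weak inequality for some operator $-\dv(\mathbf a D\,\cdot)$, where $\mathbf a$ is measurable and symmetric with $5^{-3/2}\le\mathbf a\le1$.

\begin{lemma}\label{pde}
There are $C,N$ depending only on $n$ such that the following hold for $0<\delta<1$ and $f$ Lipschitz on $B_r$.
\begin{enumerate}[(i)]
\item If $f>0$ is a supersolution and $0<s\le(1-\delta)r$, then
\[
\fint_{B_s}f+s\Big(\fint_{B_s}|Df|^\omega\Big)^{1/\omega}\le C\delta^{-N}f(0).
\]
\item If $f$ is a subsolution, then $\sup_{B_{(1-\delta)r}}f\le C\delta^{-n}\fint_{B_r}f_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (ii) is the local maximum principle (\cite{HL11}, theorem 4.1). For (i), let $B$ be a ball with $8B\subset B_r$. The weak Harnack inequality (\cite{GT01}, theorem 8.18) gives
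\[
\Big(\fint_{2B}f^m\Big)^{1/m}\le C\inf_Bf\qquad\text{for }1\le m<\frac n{n-2},
\]
where any finite $m\ge1$ is allowed if $n=2$. Testing with $\zeta^2f^{-\mu}$ gives $\int\zeta^2f^{-1-\mu}|Df|^2\le C\int f^{1-\mu}|D\zeta|^2$. For small $\mu=\mu(n)>0$ the exponent $m=(1+\mu)\omega/(2-\omega)$ is admissible, so H\"older's inequality yields
\[
\Big(\fint_B|Df|^\omega\Big)^{1/\omega}\le \frac{C\inf_Bf}{\operatorname{rad}B}.
\]
This proves (i) for $s\le r/8$. For larger $s$, cover $B_s$ by $C\delta^{-n}$ balls of radius $\delta r/16$. Join each of them to the origin by a Harnack chain of $O(1+\log\delta^{-1})$ balls.
\end{proof}

Now let $\Omega\subset\R^{n+1}$ be a region such that $A$ is disjoint from $\ov{B_\rho}\times\{0\}$. Let $A^+=A\cap(\ov{B_\rho}\times(0,\infty))$. Suppose that $(0,z^+)\in A^+$ and $z^+<\inf_{A^+}z+\rho/2$. For $1\le L\le2$ define the \textbf{upper envelope}
\[
u^L(v)=\min\{z+L|v-v'|:(v',z)\in A^+\},\qquad |v|\le\rho/4 .
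\]
It is $L$-Lipschitz and non-decreasing in $L$. Also $u^L\ge\inf_{A^+}z$ and $u^L(0)\le z^+$.

\begin{lemma}\label{envelope}
We have $|Du^L|=L$ almost everywhere on $\{v:(v,u^L(v))\notin A\}$. If $H\ge h$ on the part of $\partial\Omega$ in $B_\rho\times(0,z^++\rho/2]$, then weakly on $B_{\rho/4}$
\[
\dv\frac{Du^L}{\sqrt{1+|Du^L|^2}}\le-h .
\]
\end{lemma}

\begin{proof}
Write $u=u^L$, and let $(v',z)$ attain the minimum for $v$. If $(v,u(v))\notin A$, then $v'\ne v$ and $u$ decreases with slope $L$ from $v$ towards $v'$. This gives the first claim.

Comparison with $(0,z^+)$ shows that $z\le z^++\rho/2$ and $|v'|<\rho$. Near $(v',z)$, the open cone $\{(v'',z''):z''<u(v)-L|v-v''|\}$ lies in $\Omega$. Hence $(v',z)\in\partial\Omega$, and near this point $\Omega$ is the subgraph of a smooth function $\varphi$ with $|D\varphi(v')|\le L$. For small $\xi$,
\begin{equation}\label{support}
u(v+\xi)\le\varphi(v'+\xi)+L|v-v'|=u(v)+\varphi(v'+\xi)-\varphi(v').
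\end{equation}
The minimizing points form a compact set. So the size of the neighborhoods and the $C^2$ norms in \eqref{support} can be chosen independently of $v$, and $u$ is locally semiconcave.

Wherever $u$ is twice differentiable, \eqref{support} gives $Du(v)=D\varphi(v')$ and $D^2u(v)\le D^2\varphi(v')$. Thus the inequality holds pointwise almost everywhere. The mollifications of $u$ have Hessians bounded above, and their first and second derivatives converge almost everywhere. Fatou's lemma gives the weak inequality.
\end{proof}

Reflecting $z\mapsto-z$, we define \textbf{lower envelopes} $w^L$ from the part of $A$ below $\{z=0\}$. They are non-increasing in $L$ and satisfy the reversed inequality with $h$ in place of $-h$. If $h\ge0$, then $u^L$ is a supersolution and $w^L$ is a subsolution. For $L,L'\in[1,2]$, subtracting the two inequalities gives
\begin{equation}\label{difference}
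-\dv\big(\mathbf a\,D(u^L-w^{L'})\big)\ge2h .
\end{equation}
Here $\mathbf a$ is the average of the Hessian of $\sqrt{1+|\cdot|^2}$ over the segment from $Dw^{L'}$ to $Du^L$, so $5^{-3/2}\le\mathbf a\le1$.

\section{Main estimate}

In this section $M=\R^{n+1}$, $0<\beta\le\frac1{2n}$ and $\alpha=1+\beta$.

\begin{theorem}[Main estimate]\label{main-est}
There are $\beta$ and $\Lambda\ge1$, depending only on $n$, with the following property. Let $[p_0,q_0]$ be a chord of length $\ell_0\le1$, and suppose that $H\ge1$ in $U=B(p_0,3\Lambda\ell_0^\beta)$. Then $[p_0,q_0]$ is homotopic in $U$, with area at most $\Lambda\ell_0^\alpha$, to a concatenation of finitely many chords whose lengths satisfy
\[
\sum_i\ell_i^\alpha\le\tfrac23\ell_0^\alpha .
\]
\end{theorem}

Only the part of $\Omega$ in $U$ enters the proof. We will choose $\beta$ and then $\Lambda$ at the end. \emph{Constants written $C,N,C_0,C_1$ depend only on $n$, and not on $\beta$.}

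\subsection{Construction of an extremal chord}\hfill\\
For a path $\gamma$ in $U$ with endpoints in $A$, let
\[
G_0(\gamma)=\inf\Big\{\Lambda^{-1}\Area(\phi)+\sum_i\ell_i^\alpha\Big\}.
\]
The infimum is over homotopies $\phi$ in $U$ from $\gamma$ to finite concatenations of chords, of lengths $\ell_i$. The function $G_0$ is subadditive under concatenation and invariant under reversal. A homotopy in $U$ of area $a$ changes it by at most $a/\Lambda$. If the part of $\gamma$ outside $A$ has length $b$, then
\begin{equation}\label{excursions}
G_0(\gamma)\le b^\alpha+b^2/\Lambda .
\end{equation}
To see this, fix $\delta>0$. Divide $\gamma$ at finitely many points of $A$ so that every piece either is an excursion into $\Omega$ or has length at most $\delta$. Cone each piece to its chord, which costs area at most the square of its length. Since $\alpha>1$, the short pieces contribute nothing as $\delta\to0$.

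Write $G_0(x,y)=G_0([x,y])$. This function is continuous and at most $|x-y|^\alpha$. It suffices to prove that $G_0(p_0,q_0)\le\frac12\ell_0^\alpha$, so suppose this is false. Put $\lambda=\Lambda\ell_0^\beta\ge\ell_0$, and consider
\[
\Theta(x,y)=e^{-|x-p_0|/\lambda}\,\frac{G_0(x,y)}{|x-y|^\alpha}
\]
on chords in $U$ with $0<|x-y|\le\ell_0$. We have $\Theta(p_0,q_0)>\frac12$, and $\Theta>\frac12$ forces $|x-p_0|<\lambda$. Very short chords in $B(p_0,2\lambda)$ can be projected to $A$ with area $O(|x-y|^2)$, where the constant depends on $\Omega$. Hence $\Theta\to0$ uniformly on such chords as their length tends to $0$. So $\Theta$ attains its maximum at some chord $[p,q]$, of length $\ell\le\ell_0$, and $G_0(p,q)\ge\frac12\ell^\alpha$.

Dilate by $1/\ell$ and choose coordinates with $p=(0,\frac12)$ and $q=(0,-\frac12)$. Put
\[
G=G_0/G_0(p,q),\qquad \eps=2\ell^{1-\beta}/\Lambda\le2/\Lambda .
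\]
The ball $W=B(0,1/(2\eps))$ lies in the dilate of $U$, and $H\ge\ell$ there. In $W$ we have the following properties.
\begin{enumerate}[(G1)]
\item $G(p,q)=1$. If $1\le R\le1/(2\eps)$, every chord in $B(0,R)$ of length at most $1$ satisfies $G(x,y)\le|x-y|^\alpha+\eps R$.
\item $G$ is subadditive, and a homotopy of area $a$ changes it by at most $\eps a$.
\item $G(\gamma)\le2b^\alpha+\eps b^2$ if the part of $\gamma$ outside $A$ has length $b$.
\end{enumerate}
For (G1), maximality and $\ell/\lambda\le\eps/2$ give $G(x,y)/|x-y|^\alpha\le e^{3\eps R/4}\le1+\eps R$. The other two follow by scaling, using \eqref{excursions} for (G3).

\subsection{Moving an almost extremal chord}\hfill\\
Fix $R$ with $40\le R\le1/(2\eps)$, and let $\sigma\ge\eps R$. A \textbf{$\sigma$-chord} is a vertical chord $[x,y]$ with midpoint in $B(0,R/2)$ such that
\[
|x-y|\le1+\sigma,\qquad G(x,y)\ge1-\sigma .
\]
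By (G1) its length is at least $1-2\sigma$. A $\sigma$-chord with midpoint $(v_0,z_0)$ is \textbf{$(\rho,\tau)$-flat} if
\[
A\cap\{|v-v_0|\le\rho,\ |z-z_0|<\tfrac12-\tau\}=\emptyset .
\]
In the next two proofs we translate the midpoint to the origin. Then $x=(0,z^+)$ and $y=(0,-z^+)$ with $|z^+-\frac12|\le\sigma$. All paths and homotopies used stay in the original ball $B(0,R)$.

\begin{lemma}\label{start}
For $0<\eta<1$ there are $\rho_0,\sigma_0\in(0,\frac12)$, depending only on $\eta$ and $\beta$, such that every $\sigma$-chord with $\sigma\le\sigma_0$ is $(\rho_0,\eta\rho_0/2)$-flat.
\end{lemma}

\begin{proof}
Suppose $X=(v,z)\in A$ has $|v|\le\rho_0$ and $a=\frac12-|z|\in[\eta\rho_0/2,\frac12]$. By symmetry assume $z\ge0$. Take $\rho_0$ small and $5\sigma_0\le\rho_0^2$. Then
\[
|x-X|\le a+2\rho_0<1,\qquad |X-y|\le1-a+\sigma+\rho_0^2<1 .
\]
Apply (G2) to the triangle $xXy$, and then (G1). This gives
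\[
1-\sigma\le(a+2\rho_0)^\alpha+(1-a+\sigma+\rho_0^2)+3\sigma ,
\]
so $a-(a+2\rho_0)^\alpha\le2\rho_0^2$. The left side is concave in $a$. For small $\rho_0$ it exceeds $2\rho_0^2$ at both ends of the interval, a contradiction.
\end{proof}

\begin{lemma}\label{slide}
There are $C_0=C_0(n)\ge4$ and $\eta=\eta(n,\beta)\in(0,1)$ with the following property. Suppose a $\sigma$-chord with midpoint $(v_0,z_0)$ is $(\rho,\tau)$-flat, where
\[
\rho\le R/40,\qquad \tau,\sqrt\sigma\le\eta\min(\rho,1).
\]
Then:
\begin{enumerate}[(i)]
\item $\ell\rho^2\le C_0\sigma$.
\item Every ball of radius $\rho/100$ in $\{|v-v_0|<\rho/8\}$ contains a point $v$ over which there is a vertical chord of length at most $1+C_0\sigma$ with $G\ge1-C_0\sigma$. Its midpoint $(v,z)$ satisfies $|z-z_0|\le C_0\rho\sqrt\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For small $\eta$, the envelopes of section 2 are defined, with $h=\ell$. For $0\le\theta\le1$ put
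\[
u_\theta=u^{1+\theta},\quad w_\theta=w^{1+\theta},\quad r_\theta=\frac{(2-\theta)\rho}8,\quad
S_\theta=\sigma+\sup_{B_{r_\theta}}(1-u_\theta+w_\theta)_+ .
\]
The quantity $S_\theta$ is non-increasing in $\theta$. Flatness gives $u_\theta\ge\frac12-\tau$ and $w_\theta\le-\frac12+\tau$, so $S_0\le\sigma+2\tau$.

\medskip\noindent\emph{Step 1: the cost of sliding.}
Fix $\theta<\theta'$. Write $\delta=\theta'-\theta$, $S=S_\theta$, $u=u_{\theta'}$, $w=w_{\theta'}$, $r=r_{(\theta+\theta')/2}$ and $B=B_r$. The letter $K$ denotes constants of the form $C\delta^{-N}$. By \eqref{difference}, the functions
\[
f=u-w-1+S,\qquad f_1=u-w_\theta-1+S,\qquad f_2=u_\theta-w-1+S
\]
are positive supersolutions on $B_{r_\theta}$. Each is at most $2S$ at the origin.

Let $x_v=(v,u(v))$ and $y_v=(v,w(v))$, and let $Z$ be the set of $v\in B$ with $x_v\notin A$ or $y_v\notin A$. Almost everywhere on $Z$, lemma~\ref{envelope} gives $|Du|=1+\theta'$ or $|Dw|=1+\theta'$. Since $u_\theta$ and $w_\theta$ are $(1+\theta)$-Lipschitz, there $|Df_1|\ge\delta$ or $|Df_2|\ge\delta$. Lemma~\ref{pde}(i) now gives
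\begin{equation}\label{bad-set}
\frac{|Z\cap B_s|}{|B_s|}\le K\Big(\frac Ss\Big)^\omega,\qquad \fint_{B_s}f\le KS\qquad(0<s\le r).
\end{equation}
The first inequality persists for $s>r$, because $Z\subset B$ and $\omega\le n$.

For $v\in B$, let $b(v)$ be the length of $Z\cap[0,v]$. For $j\ge1$, let $b_j(v)$ be the length of its part in $B_{2^jS}\setminus B_{2^{j-1}S}$. Then $b\le S+\sum_j b_j$ and $b_j\le2^jS$. Polar coordinates and \eqref{bad-set} give $\fint_Bb_j\le KS2^{j(1-\omega)}$. Therefore $\fint_Bb_j^\alpha\le KS^\alpha2^{-j(\omega-\alpha)}$. As $\omega-\alpha\ge\frac1{2n}$, Minkowski's inequality yields $\fint_Bb^\alpha\le KS^\alpha$. Define
\[
c(v)=\eps\rho\int_0^1\big(1+f(sv)\big)\,ds+\big(S+b(v)\big)^\alpha .
\]
Using \eqref{bad-set}, $S\le1$ and $\eps\rho\le\sigma$, we get
\begin{equation}\label{cost}
\fint_Bc\le K(\sigma+S^\alpha).
\end{equation}

Let $v,v'\in B\setminus Z$ with $|v-v'|\le1$. Join $x$ to $x_v$ by going vertically to $(0,u(0))$ and then along the graph of $u$ over $[0,v]$. Join $y$ to $y_{v'}$ in the same way, using $w$. The two vertical pieces have total length at most $S$. So the first path has length at most $3(S+b(v))$ outside $A$. Since $S+b\le\rho$ and $\eps\max(\rho,1)\le1$, property (G3) bounds its $G$-value by $Cc(v)$. Likewise the second path has $G$-value at most $Cc(v')$.

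The segments from $(sv,u(sv))$ to $(sv',w(sv'))$, $0\le s\le1$, have length at most $4+f(sv)$. Their endpoints move with speed at most $\rho$. They therefore sweep out an area at most $4c(v)/\eps$, and (G2) gives
\begin{equation}\label{moved}
G(x_v,y_{v'})\ge1-\sigma-C\big(c(v)+c(v')\big).
\end{equation}
By (G1), $|x_v-y_{v'}|\ge1-2\sigma-C(c(v)+c(v'))$. Also $|x_v-y_{v'}|\le u(v)-w(v')+|v-v'|^2$, because $u(v)-w(v')\ge\frac12$. Hence
\begin{equation}\label{gap}
1-u(v)+w(v')\le2\sigma+|v-v'|^2+C\big(c(v)+c(v')\big).
\end{equation}

\medskip\noindent\emph{Step 2: the gap is at least $1-C\sigma$.}
The function $1-u+w$ is a subsolution. Bound it by \eqref{gap} with $v'=v$ outside $Z$, and by $S$ on $Z$. Then \eqref{bad-set}, \eqref{cost} and lemma~\ref{pde}(ii) give
\[
S_{\theta'}\le K\big(\sigma+S^\alpha+S(S/\rho)^\omega\big).
\]
Put $s_\theta=S_\theta/\min(\rho,1)$ and $\varsigma=\sigma/\min(\rho,1)$. Then $0<\varsigma\le s_\theta\le3\eta\le1$, and
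\begin{equation}\label{iteration}
s_{\theta'}\le C_1(\theta'-\theta)^{-N}\big(\varsigma+s_\theta^{1+\beta}\big).
\end{equation}
Let $\theta_j=(1-2^{-j})/4$. Suppose $s_{\theta_j}^{1+\beta}>\varsigma$ for all $j$. Then $s_{\theta_{j+1}}\le2C_1 2^{N(j+3)}s_{\theta_j}^{1+\beta}$. For $\eta$ small in terms of $n$ and $\beta$, this forces $s_{\theta_j}\to0$, which is impossible. By monotonicity it follows that $s_{1/4}^{1+\beta}\le\varsigma$. One more use of \eqref{iteration} gives
\[
S_{1/2}\le2C_14^N\sigma .
\]
This constant does not depend on $\beta$.

\medskip\noindent\emph{Step 3: conclusion.}
Return to step 1 with $\theta=\frac12$ and $\theta'=1$. Now $S\le C\sigma$ and $B=B_{5\rho/32}$. We have
\begin{equation}\label{final-bounds}
\fint_B\big(f+\rho|Df|+c\big)\le C\sigma,\qquad |Z|\le C\frac\sigma\rho|B| .
\end{equation}
Testing \eqref{difference} with a cutoff function on $B$ gives $\ell\le C\rho^{-1}\fint_B|Df|$. This proves (i).

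Next we show that the envelopes are almost horizontal. Let $|\xi|\le\sqrt\sigma$ and $v'=v+\xi$. If $v,v'\in B\setminus Z$, apply \eqref{gap} to $(v,v')$ and to $(v',v)$, and use $u-w-1\le f$. This gives
\[
|w(v')-w(v)|\le3\sigma+f(v)+f(v')+C\big(c(v)+c(v')\big).
\]
If $v$ or $v'$ lies in $Z$, use $|w(v')-w(v)|\le2\sqrt\sigma\le2\rho$ instead. By \eqref{final-bounds},
\[
\int_{B\cap(B-\xi)}|w(v+\xi)-w(v)|\,dv\le C\sigma|B| .
\]
Any translation of length at most $\diam B$ is a sum of at most $C\rho/\sqrt\sigma$ equal translations of this kind, and $B$ is convex. Averaging over all translations, and writing $\bar w=\fint_Bw$, we obtain
\[
\fint_B|w-\bar w|\le C\rho\sqrt\sigma,\qquad\text{and hence}\qquad\fint_B|u-\bar w-1|\le C\rho\sqrt\sigma .
\]
Apply lemma~\ref{pde}(ii) to the subsolutions $w-\bar w$ and $\bar w+1-u$. Since $w(0)\ge-\frac12-\sigma$ and $u(0)\le\frac12+\sigma$, we find $|\bar w+\frac12|\le C\rho\sqrt\sigma$. Thus $\fint_B|u+w|\le C\rho\sqrt\sigma$.

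By Chebyshev's inequality and \eqref{final-bounds}, for small $\eta$ every ball of radius $\rho/100$ in $B$ contains a point $v\notin Z$ with
\[
f(v)+c(v)\le C\sigma,\qquad|u(v)+w(v)|\le C\rho\sqrt\sigma .
\]
By \eqref{moved}, the chord $[x_v,y_v]$ satisfies (ii).
\end{proof}

\subsection{The estimate}\hfill\\
Take $C_0,\eta$ from lemma~\ref{slide}, and then $\rho_0,\sigma_0$ from lemma~\ref{start}. Decrease $\sigma_0$ so that $4C_0\sqrt{\sigma_0}\le\eta\rho_0$. Define
\[
\rho_k=\Big(\frac{21}{20}\Big)^k\rho_0,\qquad\sigma_k=C_0^{-k}\sigma_0,\qquad
\tau_0=\frac{\eta\rho_0}2,\qquad\tau_{k+1}=\tau_k+C_0\rho_k\sqrt{\sigma_{k+1}} .
\]
Since $C_0\ge4$, summing a geometric series gives $\tau_k\le\eta\rho_0$ for all $k$.

Let $m$ be the largest integer with $40\eps\rho_m\le\sigma_m$, and take $R=40\rho_m$. If $\Lambda$ is large in terms of $n$ and $\beta$, then
\begin{equation}\label{reach}
\rho_m\ge c(n,\beta)\,\eps^{-\chi}\ge1,\qquad\text{where}\quad\chi=\frac{\log(21/20)}{\log(21C_0/20)}\in(0,1).
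\end{equation}
The exponent $\chi$ depends only on $n$. Note also that $\eps R\le\sigma_m<\frac12$ and $\sum_{j<m}\rho_j<R/2$.

\begin{lemma}\label{induction}
For $0\le k\le m$, every $\sigma_k$-chord with midpoint in $B(0,R/2-\sum_{j<k}\rho_j)$ is $(\rho_k,\tau_k)$-flat.
\end{lemma}

\begin{proof}
The case $k=0$ is lemma~\ref{start}. Assume the claim for some $k<m$, and take a $\sigma_{k+1}$-chord as in the statement, with midpoint $(v_0,z_0)$. It is also a $\sigma_k$-chord, so it is $(\rho_k,\tau_k)$-flat. Hence lemma~\ref{slide}(ii) applies with $\sigma=\sigma_{k+1}$.

Let $|v'-v_0|\le\rho_{k+1}$. Choose a point $v''$ with $|v''-v_0|=\rho_k/10$ and $|v''-v'|\le\frac{19}{20}\rho_k$. The lemma gives a $\sigma_k$-chord with midpoint $(v,z)$ such that $|v-v''|\le\rho_k/100$ and $|z-z_0|\le\tau_{k+1}-\tau_k$. This midpoint is within $\rho_k$ of $(v_0,z_0)$, so the new chord is $(\rho_k,\tau_k)$-flat. Since $|v-v'|\le\rho_k$, there is no point $(v',z')\in A$ with $|z'-z_0|<\frac12-\tau_{k+1}$.
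\end{proof}

\begin{proof}[Proof of the main estimate]
Choose $\beta=\min(\chi/2,\frac1{2n})$, so that $(1-\beta)(1+\chi)\ge1$. The chord $[p,q]$ is a $\sigma$-chord for every $\sigma\ge\eps R$. By lemma~\ref{induction} it is $(\rho_m,\tau_m)$-flat. Lemma~\ref{slide}(i) with $\sigma=\eps R$ gives $\ell\rho_m^2\le40C_0\eps\rho_m$. By \eqref{reach} and $\ell\le1$,
\[
\ell\le C\eps^{1+\chi}=C(2/\Lambda)^{1+\chi}\ell^{(1-\beta)(1+\chi)}\le C(2/\Lambda)^{1+\chi}\ell .
\]
This is false for $\Lambda=\Lambda(n)$ large.
\end{proof}

\section{Proof of the theorems}

From now on $\Omega\subset M$ satisfies $H\ge n\kappa+1$. A sphere of radius $r$ has mean curvature at most $n\kappa+n/r$. Comparing with a sphere that touches $\partial\Omega$ from inside gives
\begin{equation}\label{inradius}
d(x,A)\le n\qquad\text{for all }x\in M .
\end{equation}
Long chords will be reduced to short ones by the usual second variation argument, as in~\cite{Fra61,Xue26}.

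\begin{lemma}\label{long}
Given $0<\ell_*\le D$, there is $\delta_0=\delta_0(n,\kappa,\ell_*,D)>0$ with the following property. For every chord $[p,q]$ of length in $[\ell_*,D]$ there are $x,y\in A$ with
\[
d(x,p),\ d(y,q)\le\ell_*/3,\qquad d(x,y)\le d(p,q)-\delta_0 .
\]
\end{lemma}

\begin{proof}
Let $r=\ell_*/3$. For small $\mu>0$, minimize
\[
\Phi(x,y)=d(x,y)+\mu\big(d(x,p)^2+d(y,q)^2\big)
\]
over $x\in A\cap\ov{B(p,r)}$ and $y\in A\cap\ov{B(q,r)}$. If the minimizer has $d(x,p)=r$ or $d(y,q)=r$, we are done with $\delta_0=\mu r^2$.

Otherwise, note that $d(x,y)\ge r$ and that both partial gradients of $\Phi$ have length $1+O(\mu)$. So $x,y\in\partial\Omega$, and these gradients are outward normals. The tangent spaces of $\partial\Omega$ at $x$ and $y$ are therefore within $O(\mu)$ of the normal spaces of $[x,y]$. Choose orthonormal bases of them that are within $O(\mu)$ of a parallel normal frame along $[x,y]$. Summing the $n$ corresponding second variations along $\partial\Omega\times\partial\Omega$ gives
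\[
0\le2n\kappa\tanh\big(\tfrac\kappa2d(x,y)\big)+O(\mu)-\big(1-O(\mu)\big)\big(H(x)+H(y)\big)\le-2+O(\mu).
\]
The implied constants depend only on $n,\kappa,\ell_*,D$. For small $\mu$ this is impossible.
\end{proof}

\begin{proof}[Proof of theorem~\ref{filling}]
Use conformal coordinates $X$ centered at $x$, in which the metric is $\psi^{-2}|dX|^2$ with $\psi=1-\kappa^2|X|^2/4$. The chord is a straight segment in these coordinates. The Euclidean mean curvature $H_E$ satisfies $H=\psi H_E+n\partial_\nu\psi$, where $\nu$ is the inward Euclidean unit normal. So $H_E\ge\frac12$ in a ball of radius $r_0(n,\kappa)$, on which the two metrics are comparable. After a fixed dilation, the main estimate applies in this ball.

Suppose $\ell\le\ell_*$, with $\ell_*=\ell_*(n,\kappa)$ small. Apply the main estimate to $[x,y]$, then to each resulting chord, and so on. After $k$ rounds the lengths satisfy $\sum\ell_i^\alpha\le C(2/3)^k\ell^\alpha$. Summing geometric series, the total area is at most $C\ell^\alpha$ and all homotopies stay in $B(x,C\ell^\beta)$. For small $\ell_*$ this ball lies in the one where the main estimate applies. For $k$ large, we finish by projecting the remaining chords to $A$. This costs area at most $C(\Omega)\sum\ell_i^2$, which tends to $0$ as $k\to\infty$.

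If $\ell_*<\ell\le D$, lemma~\ref{long} replaces the chord by two chords of length at most $\ell_*$ and one of length at most $\ell-\delta_0$. The homotopy has area and diameter bounded in terms of $n,\kappa,D$. After at most $D/\delta_0+1$ such steps, only chords of length at most $\ell_*$ remain.
\end{proof}

\begin{proof}[Proof of corollary~\ref{linear}]
If $\ell\le1$, cone the path to its chord and apply theorem~\ref{filling}. Otherwise divide it into at most $2\ell$ pieces of length at most $1$, and join the division points to $A$ using \eqref{inradius}. This gives at most $2\ell$ paths of length at most $2n+1$ with endpoints in $A$. Treat each of them in the same way.
\end{proof}

\begin{proof}[Proof of theorems~\ref{waist-Rn} and~\ref{waist}]
Identify $M$ with an open convex subset of $\R^{n+1}$ in which geodesics are straight lines, using the Klein model if $\kappa>0$. Lengths and areas are still measured in the metric of $M$. The word \emph{bounded} means bounded in terms of $n$ and $\kappa$.

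\medskip\noindent\emph{Step 1: slicing the complement of a graph.}
Take a maximal $1$-separated subset of $\Int A$. Perturb it slightly within $\Int A$ so that no $n+3$ of its points lie on a sphere. By \eqref{inradius} it is $(n+2)$-dense in $M$. Its Delaunay triangulation therefore has simplices of bounded diameter, and each unit ball meets boundedly many of them.

Let $\Gamma$ be the $1$-skeleton. In the barycentric subdivision, let $P$ be the subcomplex spanned by the barycenters of the simplices of dimension at least $2$. Then $\dim P=n-1$. Every top simplex of the subdivision is the join of its parts in $\Gamma$ and in $P$. Projection along the join lines is a continuous map $\pi:M\setminus\Gamma\to P$.

For an edge $e$, let $P_e\subset P$ be the finite subcomplex spanned by the barycenters of the simplices that properly contain $e$. For $\xi\in P_e$, let $T(\xi,e)$ be the triangle spanned by $\xi$ and $e$. It meets $\Gamma$ exactly in $e$. Each fiber $\pi^{-1}(\xi)$ lies in the union of the triangles $T(\xi,e)$ with $\xi\in P_e$. There are boundedly many of them, and each has bounded diameter and area.

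It now suffices to find a homeomorphism $\Psi$ of $M$, of bounded displacement, such that
\begin{equation}\label{goal}
\Psi(\Gamma)\subset\Int A,\qquad\mathcal H^2\big(\Psi(T(\xi,e))\big)\text{ is bounded}.
\end{equation}
Indeed, we can then take $F=\pi\circ\Psi^{-1}|_{\ov\Omega}$.

\medskip\noindent\emph{Step 2: disks in general position.}
For each edge $e$, choose a segment $e_0=[x',y']$ in its relative interior such that $e\setminus e_0$ and the points $x',y'$ lie in $\Int A$. Apply theorem~\ref{filling} to $e_0$, and push the resulting path slightly into $\Int A$. Extend the homotopy to $Q=[0,1]\times[-1,2]$, constantly in the second variable, and mollify. This gives a smooth map
\[
j_e(s,t)=(1-s)x'+sy'+t\,h_e(s,t),\qquad(s,t)\in Q,
\]
of bounded area and diameter. It sends $\{0,1\}\times[0,1]$ and $[0,1]\times\{1\}$ into $\Int A$. These properties survive $C^1$-small changes of $h_e$, and the family of disks is locally finite.

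By general position we may assume that each $j_e$ is an immersion with $j_e^{-1}(\Gamma)=\{t=0\}$. If $n\ge4$, we may also assume that the $j_e$ are disjoint embeddings.

If $n=3$, there may be isolated transverse double points, away from $\partial Q$, $\{t=0\}$ and $\{t=1\}$. We remove them by the standard finger move. For each double point, choose an arc in one sheet from that point to $\partial Q$. Choose the arcs disjoint, and avoiding $\{t=0\}$ and the other double points. Push the other sheet along the arc until it passes over the boundary. This replaces a small disk by a thin capped tube of arbitrarily small area and creates no new intersections. The diameters stay bounded. So for all $n\ge3$ we may take the $j_e$ to be disjoint embeddings.

Next approximate each $h_e$ in $C^1$ by a generic polynomial map of degree at most $d_e$, where $d_e\ge n$ is large. We claim that the following then holds.
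\begin{enumerate}[$(*)$]
\item Let $\Pi$ be an affine $2$-plane containing an edge $e'$. If $e'\ne e$, only finitely many $s$ have $j_e(s,t)\in\Pi$ for some $t\ne0$. If $e'=e$, only finitely many $s$ have $h_e(s,t)$ parallel to $\Pi$ for some $t$.
\end{enumerate}
Fix $e'$ and distinct rationals $s_1,\dots,s_n\in[0,1]$. The values $h_e(s_i,t_i)$ can be prescribed independently. So requiring the condition in $(*)$ at all $n$ points $(s_i,t_i)$ has codimension $n(n-1)$. The choices of $\Pi$ and of $t_1,\dots,t_n$ provide only $(n-1)+n$ parameters, and $2n-1<n(n-1)$ for $n\ge3$. Thus for almost every $h_e$, each set of values $s$ in $(*)$ contains fewer than $n$ rationals. Being semialgebraic, it is finite.

\medskip\noindent\emph{Step 3: moving the edges.}
Fix $e$ and write $j=j_e$. Choose polynomial vector fields $\nu_1,\dots,\nu_{n-1}$ on $Q$ that complete $\partial_sj,\partial_tj$ to a basis. For small $r$, the map
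\[
J(s,t,y)=j(s,t)+\sum_i y_i\nu_i(s,t)
\]
embeds $Q\times\{|y|\le r\}$ onto a set $N_e$ with $N_e\cap\Gamma=e_0$. We take the radii so small that the $N_e$ are disjoint and of bounded diameter.

Let $k:[0,1]\to[0,1]$ be piecewise linear, zero exactly at the endpoints, and equal to $1$ except very near them. Then $j(s,k(s))\in\Int A$ for all $s$. Let $\varpi$ be the piecewise linear function with nodes $\varpi(-1)=0$, $\varpi(0)=1$, $\varpi(2)=0$. In the coordinates given by $J$, define on $N_e$
\[
\Psi(s,t,y)=\big(s,\ t+k(s)(1-|y|/r)\varpi(t),\ y\big).
\]
This is a homeomorphism of $N_e$ that fixes its boundary and maps $e_0$ into $\Int A$. Extend $\Psi$ by the identity outside $\bigcup_eN_e$. It has bounded displacement, and $\Psi(\Gamma)\subset\Int A$. We claim that
\begin{equation}\label{thin}
\limsup_{r\to0}\ \sup_{T}\ \mathcal H^2\big(\Psi(T\cap N_e)\big)\le\Area(j),
\end{equation}
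where $T$ ranges over all the triangles $T(\xi,e')$. Each triangle meets boundedly many of the sets $N_e$. So \eqref{thin} implies \eqref{goal} once each radius is chosen small enough.

\medskip\noindent\emph{Step 4: proof of \eqref{thin}.}
By compactness, it suffices to consider $r_i\to0$ and $T_i=T(\xi_i,e')\to T=T(\xi,e')$. Let $Y_i$ be the set $\Psi(T_i\cap N_e)$, written in the coordinates $(s,t,y)$. These sets are semialgebraic, have dimension at most $2$, and have complexity independent of $i$. Hence there is $m_0$, independent of $i$, such that almost every fiber of the projection of $Y_i$ to any coordinate $2$-plane has at most $m_0$ points (see~\cite{BCR98}, section 9.3).

If one of the two coordinates is a $y$-coordinate, the projection has area $O(r_i)$. Let $m_i(s,t)\le m_0$ be the number of points of $Y_i$ over $(s,t)$. The area formula gives
\[
\mathcal H^2\big(\Psi(T_i\cap N_e)\big)\le\int_Qm_i\,|\partial_sj\wedge\partial_tj|\,ds\,dt+O(r_i).
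\]
By Fatou's lemma, it remains to show that $\limsup_i m_i\le1$ almost everywhere. Let $\Pi$ be the plane of $T$, and fix $s\in(0,1)$ outside the finite set given by $(*)$.

If $e'\ne e$, then $T$ misses the arc $j(\{s\}\times[-1,2])$. Hence $m_i(s,\cdot)=0$ for large $i$.

If $e'=e$, then $T$ meets this arc only at $j(s,0)$. Near that point $T_i$ is a half-plane bounded by the $s$-axis. It meets the slice on which $s$ is constant in a smooth arc $(t_i(a),y_i(a))$, $a\ge0$, starting at $(0,0)$. These arcs converge smoothly as $i\to\infty$. For large $i$ they contain all points of $T_i\cap N_e$ in the slice.

Since $\partial_tj(s,0)=h_e(s,0)$ is not parallel to $\Pi$, the limit arc has $y'(0)\ne0$. So $\frac d{da}|y_i|\ge c>0$ for small $a$ and large $i$. Along the part of the arc with $|y_i|\le r_i$, the $t$-coordinate of the image under $\Psi$ therefore has derivative at most
\[
O(1)-\frac{c\,k(s)}{2r_i},
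\]
which is negative for large $i$. This coordinate is thus injective on the arc, and $m_i(s,\cdot)\le1$. This proves \eqref{thin} and the theorems.
\end{proof}

\begin{thebibliography}{BCR98}
\bibitem[BCR98]{BCR98} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.
\bibitem[Fra61]{Fra61} T. Frankel, \emph{Manifolds with positive curvature}, Pacific J. Math. 11 (1961), 165--174.
\bibitem[Ge26]{Ge26} J. Ge, \emph{Unbounded mean convex domains in Euclidean space}, arXiv:2605.16802.
\bibitem[GT01]{GT01} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem[Gro17]{Gro17} M. Gromov, \emph{A dozen problems, questions and conjectures about positive scalar curvature}, arXiv:1710.05946.
\bibitem[Gro19]{Gro19} M. Gromov, \emph{Mean curvature in the light of scalar curvature}, Ann. Inst. Fourier 69 (2019), 3169--3194.
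\bibitem[Gro23]{Gro23} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.
\bibitem[HL11]{HL11} Q. Han and F. Lin, \emph{Elliptic partial differential equations}, second edition, Courant Lecture Notes 1, 2011.
\bibitem[Ilm96]{Ilm96} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996), 443--467.
\bibitem[LM23]{LM23} Y. Liokumovich and D. Maximo, \emph{Waist inequality for 3-manifolds with positive scalar curvature}, arXiv:2012.12478.
\bibitem[LW23]{LW23} Y. Liokumovich and Z. Wang, \emph{On the waist and width inequality in complete 3-manifolds with positive scalar curvature}, arXiv:2308.04044.
\bibitem[OAI26]{OAI26} OpenAI, \emph{Positive scalar curvature and uniform codimension-two width} and \emph{Spectral scalar curvature and uniform Urysohn width}, preprints, 2026, github.com/openai/math.
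\bibitem[WZ21]{WZ21} Z. Wang and B. Zhu, \emph{Uryson width of three dimensional mean convex domain with non-negative Ricci curvature}, arXiv:2109.12715.
\bibitem[Xue26]{Xue26} H. Xue, \emph{A Frankel type theorem in Euclidean and hyperbolic spaces}, arXiv:2605.19679.
\end{thebibliography}

\end{document}
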